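\documentclass{amsart}
\usepackage[letterpaper,margin=1.25in]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Obar}{\overline{\mathcal{O}}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\con}{\mathrm{con}}
\DeclareMathOperator{\Li}{Li}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Gopakumar--Vafa Integrality at the Conifold and Landau--Ginzburg Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the all-genus Gopakumar--Vafa integrality of the quintic threefold continues $p$-adically to every ordinary point of the mirror moduli space. At the Landau--Ginzburg point this gives an integrality theorem for Fan--Jarvis--Ruan--Witten invariants, with congruences between different genera. At the conifold point it gives a form of the gap summed over all genera: the free energy is that of the resolved conifold plus a remainder which is itself Gopakumar--Vafa integral.
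\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

The free energies $F_g$ of the quintic threefold have three distinguished expansions. At large radius they count curves, and the Gopakumar--Vafa formula \cite{GV98}, proved by Ionel and Parker \cite{IP18}, packs all genera into one series with integer coefficients. At the conifold point they obey the gap condition of Huang, Klemm, and Quackenbush \cite{HKQ09}: each $F_g$ has a single universal polar term. At the Landau--Ginzburg point they generate the Fan--Jarvis--Ruan--Witten (FJRW) invariants of the Fermat quintic.

The last two descriptions became theorems only recently. The gap was proved for local $\mathbb P^2$ by Brini \cite{Bri25}, for topological recursion on toric mirror curves by Chen, Chen, Fang, and Zong \cite{CCFZ26}, and for the quintic by Chang, Guo, You, and Zhang \cite{CGYZ26}. The Landau--Ginzburg description is due to Guo, Janda, and Ruan \cite{GJR26}. These results treat one genus at a time, and the gap asserts nothing about its remainder beyond holomorphy. To our knowledge, no counterpart of the Gopakumar--Vafa formula has been available for the quintic at either point. Neither point has a curve degree to expand in, and continuation over the complex numbers destroys the integrality of Taylor coefficients.

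On the arithmetic side, Kontsevich, Schwarz, and Vologodsky \cite{KSV06} explained genus-zero integrality through the Frobenius map of the mirror family; see also Stienstra \cite{Sti02} and Beukers and Vlasenko \cite{BV23}. Schwarz and Vologodsky \cite{SV08} restated higher-genus integrality at large radius in terms of Frobenius. Our model for leaving the large-radius point is Katz's treatment of Eisenstein series \cite{Kat75,Kat76}, in which congruences visible at the cusp are carried to CM points by the $q$-expansion principle.

\subsection{Main result}

We show that Gopakumar--Vafa integrality belongs to the whole $p$-adic moduli space of the mirror quintic. Fix a prime $p>5$. Let $W$ be the Witt ring of $k=\overline{\mathbb F}_p$, with Frobenius $\varphi$, and let $K=W[1/p]$. Put
\[
q=e^\lambda,\qquad Q=e^t,\qquad s(\lambda)=e^{\lambda/2}-e^{-\lambda/2},\qquad \Lambda=W[[q-1,Q-1]]\subset K[[\lambda,t]].
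\]
Let $\sigma$ act by $\varphi$ on coefficients and by $(\lambda,t)\mapsto(p\lambda,pt)$. We call $\Gcal\in\lambda^{-2}K[[\lambda^2,t]]$ \emph{GV-integral} if
\begin{equation}\label{eq:def}
s(\lambda)^2\Bigl(\Gcal-\frac1p\,\sigma\Gcal\Bigr)\in\Lambda .
\end{equation}
At large radius, with $W[[q-1,Q]]$ in place of $\Lambda$, this condition says exactly that the Gopakumar--Vafa invariants are $p$-integral.

Let $F_g^{\LG}(\tau)$ and $F_g^c(\tau)$ be the Landau--Ginzburg and conifold expansions, normalized as in Section~\ref{sec:expansions}. The latter depends on the choice of a holomorphic period $\omega_0$. Let $c_g$ be the degree-zero Gromov--Witten invariant for $g\geq2$, and put $c_0=c_1=0$. As usual, the genus-zero potential is defined up to a quadratic polynomial and the genus-one potential up to a constant; we call these the \emph{unstable terms}. Finally, put
\[
h(z)=\sum_{0\leq 5n<p}\frac{(5n)!}{n!^5}z^n,\qquad
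\Fcal^{\con}=-\sum_{j\geq1}\frac{Q^j}{j\,s(j\lambda)^2}.
\]
The series $\Fcal^{\con}$ is the free energy of the resolved conifold. We continue it to $Q=1$ genus by genus.

\begin{thm}[$=$ Theorems~\ref{thm:regular} and~\ref{thm:conifold}]\label{thm:intro}
The following hold for a suitable choice of unstable terms.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $p\equiv1\pmod 5$, there are $\Omega_0,\Omega_1\in W^\times$ such that
\begin{equation}\label{eq:intro-LG}
\sum_{g\geq0}(-1)^{g-1}\lambda^{2g-2}\Bigl(\Omega_0^{2g-2}F_g^{\LG}(t/\Omega_1)-c_g\Bigr)
\end{equation}
is GV-integral.
\item If $h(5^{-5})\not\equiv0\pmod p$, there are a period $\omega_0$ and a unit $\Omega\in W^\times$ such that
\begin{equation}\label{eq:intro-con}
\sum_{g\geq0}(-1)^{g-1}\lambda^{2g-2}\Bigl(\Omega^{2g-2}F_g^{c}(\Omega t/\sqrt5)-c_g\Bigr)=\Fcal^{\con}+\Gcal
\end{equation}
with $\Gcal$ GV-integral.
\item At every ordinary smooth fiber of the mirror family, the expansion of the free energy in the canonical coordinate is GV-integral.
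\end{enumerate}
\end{thm}

The hypothesis of (2) holds, for example, for $p=7,11,13$. Two consequences show what \eqref{eq:def} contains. Write $F_g^{\LG}=\sum_n\Theta_{g,n}\tau^n/n!$. In case (1), the $\Theta_{g,n}$ satisfy Kummer congruences jointly in $g$ and $n$, as well as the von Staudt congruence
\begin{equation}\label{eq:intro-staudt}
p\,\Theta_{g+\frac{p-1}2,\,n}\equiv(-1)^{\frac{p-1}2}\,\frac{2g-2}{\bigl(\frac{p-1}5\bigr)!^{\,5}}\;\Theta_{g,n}\pmod p
\qquad(2g<p-1,\ n\geq1,\ 2g+n\geq4).
\end{equation}
In case (2), let $Z$ be the exponential of \eqref{eq:intro-con}. Then, up to a constant factor,
\begin{equation}\label{eq:intro-product}
\frac{Z(t+\lambda)\,Z(t-\lambda)}{Z(t)^2}\in(1-Q)\,\Lambda^\times .
\end{equation}
The genus expansion of this ratio therefore sums to an analytic function on the open $p$-adic bidisc, whose only zero is a simple one along the conifold divisor.

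The theorem has definite limits. It takes large-radius integrality as an input and does not reprove it. It says nothing at non-ordinary primes, which at the Landau--Ginzburg point are those with $p\not\equiv1\pmod5$. It also does not fix the holomorphic ambiguity in high genus.

\subsection{Method}

The argument rests on three observations. First, although the periods entering $F_g$ are transcendental, modulo each power of $p$ they are \'etale over the field of rational functions on moduli. By finite generation, the whole left side of \eqref{eq:def} is then defined over one unramified ring $\Ical$. Integrality in $\Ical$ can be tested by expanding at any point, and at large radius it is the theorem of Ionel and Parker.

Second, at an ordinary point the $p$-adic continuation selects the polarization spanned by the periods of Frobenius slopes $0$ and $1$. We show that this is the FJRW polarization at the Landau--Ginzburg point and a conifold polarization at the conifold point. No Feynman-graph correction is needed at either point.

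Third, the Frobenius lift $Q\mapsto Q^p$ continues to a lift of the same form in the local flat coordinate. This is the theory of canonical coordinates \cite{Del81,Sti02,Yu13}, and we prove the cases we use directly.

Section~\ref{sec:setup} fixes notation and states the results we quote. Section~\ref{sec:global} constructs $\Ical$ and proves the global identity. Section~\ref{sec:local} identifies the local periods and coordinates. Section~\ref{sec:assembly} deduces the theorem, calibrates the conifold coordinate, and derives the congruences.

\subsection{Statement on the usage of artificial intelligence}

This paper was written by an AI system. Its proofs have not been checked by a human reader.

\section{Setup and the Frobenius structure}\label{sec:setup}

This section collects the enumerative and $p$-adic results on which the proof depends.

\subsection{The potentials at large radius}

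Let $F_g^+=\sum_{d\geq1}N_{g,d}Q^d$ be the positive-degree Gromov--Witten series of the quintic. Put
\[
F_0=\tfrac56t^3+F_0^+,\qquad F_1=-\tfrac{25}{12}t+F_1^+,\qquad F_g=c_g+F_g^+\quad(g\geq2).
\]
By \cite{IP18} there are integers $n_{g,d}$ with
\begin{equation}\label{eq:GV}
\Fcal^+:=\sum_{g\geq0}(-1)^{g-1}\lambda^{2g-2}F_g^+
=\sum_{g\geq0}\sum_{d,j\geq1}(-1)^{g-1}\frac{n_{g,d}}{j}\,s(j\lambda)^{2g-2}Q^{jd}.
\end{equation}

Let $D=z\,d/dz$ and $\Delta=1-5^5z$. The Picard--Fuchs equation is
\begin{equation}\label{eq:PF}
D^4y=5z(5D+1)(5D+2)(5D+3)(5D+4)y .
\end{equation}
Let $I_j=(\log z)^j/j!+\cdots$, $0\leq j\leq3$, be its Frobenius basis at $z=0$. The mirror map is $t=I_1/I_0$. Put $J=Dt$ and $\partial=J^{-1}D=Q\,d/dQ$. The series $I_0$, $J$, and $Q/z$ lie in $1+z\Z_p[[z]]$ \cite{BV23}. The mirror theorems in genus zero \cite{Giv96,LLY97} and genus one \cite{Zin09} give
\begin{gather}
5I_2=I_0\,\partial F_0,\qquad 5I_3=I_0\,(t\,\partial F_0-2F_0),\qquad C:=\partial^3F_0=\frac{5}{\Delta I_0^2J^3},\label{eq:genus0}\\
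F_1=-\tfrac{31}3\log I_0-\tfrac12\log J-\tfrac1{12}\log\Delta-\tfrac{25}{12}\log z.\label{eq:genus1}
\end{gather}
For $g\geq2$, Chang, Guo, and Li \cite{CGL21} proved that there is a polynomial $P_g$ over $\Q$ with
\begin{equation}\label{eq:finite}
F_g=(I_0^2\Delta)^{g-1}P_g\Bigl(\frac{DJ}J,\frac{DI_0}{I_0},\frac{D^2I_0}{I_0},\frac{D^3I_0}{I_0},\frac1\Delta\Bigr).
\end{equation}

\subsection{The two local expansions}\label{sec:expansions}

Let $\omega_0,\omega_1$ be local solutions of \eqref{eq:PF}, and put $\tau=\omega_1/\omega_0$. Substituting $I_0\mapsto\omega_0$ and $J\mapsto D\tau$ in the formulas for $C$, $F_1$, and $F_g$ defines local potentials, with $C$ replaced by the third $\tau$-derivative of the genus-zero potential. We use two such substitutions.

At the Landau--Ginzburg point put $z=x^{-5}$. There are solutions $\omega_j\in x^{j+1}(1+x^5\Q[[x^5]])$ for $0\leq j\leq3$, and the pair $(\omega_0,\omega_1)$ defines $F_g^{\LG}$. A direct computation shows that $F_0^{\LG}$ and $F_1^{\LG}$ are power series in $\tau$.

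At the conifold point the exponents are $0,1,1,2$. The local monodromy is unipotent, and its logarithm has rank one. Let $\omega_1=\Delta+O(\Delta^2)$ be the vanishing period, which spans the image of this logarithm. Any holomorphic solution $\omega_0=1+O(\Delta)$ then defines $F_g^c$.

\begin{thm}\label{thm:quoted}
Let $g\geq2$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item \textup{\cite[Theorem~1.1]{GJR26}} The series $F_g^{\LG}$ is the genus-$g$ FJRW potential of the Fermat quintic, up to a rescaling of $\lambda$ and $\tau$ that depends only on conventions. In particular $F_g^{\LG}\in\Q[[\tau]]$.
\item \textup{\cite[Theorem~2]{CGYZ26}} For every choice of $\omega_0$,
\[
(-1)^{g-1}F_g^c=\frac{B_{2g}}{2g(2g-2)}\,(\sqrt5\,\tau)^{2-2g}+O(1).
\]
\end{enumerate}
\end{thm}

Each Laurent coefficient in (2) is a polynomial over $\Q$ in the two free coefficients of $\omega_0$. Hence (2) also holds when $\omega_0$ has coefficients in $K$.

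\subsection{The Frobenius structure}

Let $\Ocal_E$ be the $p$-adic completion of $W[z]_{(p)}$, and let $E=\Ocal_E[1/p]$. For a local parameter $x$, let $\Ocal_x$ be the $p$-adic completion of $W[[x]][1/x]$, and let $\sigma_x$ be the $\varphi$-semilinear lift of Frobenius with $x\mapsto x^p$. These rings are complete discrete valuation rings with uniformizer $p$. A bar denotes the completed maximal unramified extension. Derivations and lifts of Frobenius extend uniquely to it.

The kernel of $d/dx$ on $\Obar_x$ is $W$. Indeed, the decomposition $\Obar_x=\bigoplus_{i<p}x^i\sigma_x(\Obar_x)$ shows that a constant is $\sigma_x$ of a constant, and $\bigcap_n\sigma_x^n(\Obar_x)=W$.

For a function $y$, put $V(y)=(y,Dy,D^2y,D^3y)^{\mathsf T}$. The vectors $V(y)$ attached to solutions of \eqref{eq:PF} are the horizontal sections of a connection $\nabla$ of rank four. By Poincar\'e duality, this is the invariant part of the third cohomology of the Dwork pencil $\sum X_i^5=x\prod X_i$, where $z=x^{-5}$. It therefore carries an overconvergent Frobenius structure: a matrix over $E$ defines a $\sigma_z$-semilinear map $\Phi_{\sigma_z}$ preserving horizontal sections. We recall its standard properties, after multiplying it by a unit scalar if necessary.

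\begin{prop}\label{prop:frobenius}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item At $z=0$ the matrix has entries in $W[[z]][1/p]$, and
\[
\Phi_{\sigma_z}V(I_j)=p^j\sum_{i\leq j}\alpha_iV(I_{j-i}),\qquad \alpha_0=1,\quad\alpha_1=0 .
\]
\item There is a horizontal symplectic form which Frobenius multiplies by $p^3$ times a unit.
\item Let $x$ be a parameter at a smooth fiber of the pencil, or let $x=\Delta$. Choose a basis in which $\nabla$ is regular on the disc $|x|<1$, respectively has only a logarithmic pole at $x=0$ with nilpotent residue. Then the matrix of $\Phi_{\sigma_x}$ has entries in $W[[x]][1/p]$.
\item If $p\equiv1\pmod5$, the slopes of Frobenius at the Fermat fiber are $0,1,2,3$.
\item The ratio $I_0(z)/I_0(z^p)$ is a unit in the $p$-adic completion of $\Z_p[z,1/h]$, and is congruent to $h$ modulo $p$.
\end{enumerate}
\end{prop}

For (1) see \cite{KSV06,Sha09,BV25}. Part (2) is Poincar\'e duality. Part (3) is crystalline base change at smooth fibers; at the conifold it is the extension of an overconvergent Frobenius structure across a regular singularity \cite[\S17.5]{Ked10}. Part (4) is Stickelberger's theorem for the Jacobi sums of the Fermat quintic. Part (5) is Dwork's congruence \cite{Dwo69,MV16}.

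Frobenius structures for different lifts are related by Taylor's formula. Let $R\subset\Obar_E$ be a complete subring containing $\Ocal_E$, with uniformizer $p$, and stable under a derivation $\partial$ with $\partial z\in R^\times$. Let $a,b$ be continuous $\varphi$-semilinear homomorphisms from $R$ to one of our rings, congruent modulo $p$. There is a unique $\delta\equiv0\pmod p$ such that
\begin{equation}\label{eq:taylor}
b=\sum_{n\geq0}\frac{\delta^n}{n!}\,a\,\partial^n,\qquad
a=\sum_{n\geq0}\frac{(-\delta)^n}{n!}\,b\,\partial^n,\qquad
\Phi_b=\sum_{n\geq0}\frac{\delta^n}{n!}\,\Phi_a\nabla_\partial^n .
\end{equation}
One finds $\delta$ by applying the first identity to $z$. That identity then holds on all of $R$, because $R$ is unramified over $\Ocal_E$.

\section{Continuation of the all-genus series}\label{sec:global}

This section shows that the large-radius integrality statement is defined over an unramified extension of $\Ocal_E$.

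\subsection{The period ring}

Define vectors $e_0,\dots,e_3$ by
\begin{equation}\label{eq:frame}
\begin{aligned}
V(I_0)&=e_0, & 5V(I_2)&=\partial F_0\,e_0+\partial^2F_0\,e_1+e_2,\\
V(I_1)&=te_0+e_1,\quad & 5V(I_3)&=(t\,\partial F_0-2F_0)e_0+(t\,\partial^2F_0-\partial F_0)e_1+te_2+e_3 .
\end{aligned}
\end{equation}
By \eqref{eq:genus0} and the Leibniz rule, their entries are differential polynomials in $I_0$, $J$, and $C$, with $J$ inverted. They form a basis over $\Ocal_z$. The connection is strictly triangular in this basis, with $\nabla e_0=0$ and $\nabla_\partial e_1=-e_0$. By Proposition~\ref{prop:frobenius}(1), Frobenius is triangular with diagonal $1,p,p^2,p^3$. By \eqref{eq:taylor}, this holds for every lift.

Let $\Ical$ be the closure of $\Ocal_z\cap E(I_0,J)$ in $\Ocal_z$. It is a complete discrete valuation ring, and
\begin{equation}\label{eq:saturated}
\Ical[1/p]\cap\Ocal_z=\Ical .
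\end{equation}
Fix an embedding $\Obar_E\subset\Obar_z$.

\begin{lem}[Rationality of the periods]\label{lem:ring}
For $y=I_0$ and $y=J$, the ratios $Dy/y$ and $\sigma_z(y)/y$ lie in $\Ocal_E$. The ring $\Ical$ is stable under $\partial$ and $\sigma_z$, and is contained in $\Obar_E$.
\end{lem}

\begin{proof}
Write $\Phi=\Phi_{\sigma_z}$. Modulo the line spanned by $e_0$, the iterates of $\Phi$ tend to zero. Since $\Phi e_0=e_0$, some standard basis vector $v\in E^4$ has iterates which do not tend to zero. Along a subsequence, the lines spanned by the vectors $\Phi^nv\in E^4$ converge to the line spanned by $e_0$. As $E$ is complete, $e_0/I_0\in E^4$. In particular $DI_0/I_0\in E$. The first entry of $\Phi(e_0/I_0)$ is $I_0/\sigma_z(I_0)$, so this ratio lies in $E$ as well.

The same argument applies to $p^{-1}\Phi$ on the second exterior power and to $e_0\wedge e_1=V(I_0)\wedge V(I_1)$. Two of the entries of this vector are $I_0^2J$ and $D(I_0^2J)$. We obtain the same two conclusions for $I_0^2J$, and hence for $J$. All these ratios lie in $E\cap\Ocal_z=\Ocal_E$, and the stability of $\Ical$ follows.

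Finally, let $u\in\Ocal_E^\times$. The equation $\sigma_z(y)=uy$ has a solution in $\Obar_E^\times$, obtained from one Kummer equation and a sequence of Artin--Schreier equations. Every solution in $\Obar_z$ is a $\Z_p$-multiple of that one. Thus $I_0,J\in\Obar_E$.
\end{proof}

Let $\sigma$ be the lift of Frobenius on $\Ocal_z$ with $\sigma(Q)=Q^p$. It satisfies $\partial\sigma=p\,\sigma\partial$.

\begin{lem}[The canonical lift]\label{lem:lift}
The lift $\sigma$ preserves $\Ical$, and $\Phi_\sigma e_1=pe_1$. Moreover $F_0^+-p^{-3}\sigma F_0^+\in\Ical[1/p]$.
\end{lem}

\begin{proof}
The displacement between $a=\sigma$ and $b=\sigma_z$ is $\delta=\sigma_z(t)-pt$, which lies in $pzW[[z]]$. Since $\alpha_1=0$, formula \eqref{eq:frame} gives
\[
\Phi_{\sigma_z}e_1=pe_1-\delta e_0 .
\]
The vectors $e_j$ have entries in $\Ical$, so $\delta\in p\Ical$ by \eqref{eq:saturated}. Taylor's formula now shows that $\sigma(\Ical)\subset\Ical$, that $\Phi_\sigma$ is defined over $\Ical[1/p]$, and that $\Phi_\sigma e_1=pe_1$.

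The map $\Phi_\sigma$ acts on horizontal sections as $\Phi_{\sigma_z}$ does. Regard $V(I_3)$ as a polynomial in $t$ over $K[[z]]$. Since $\sigma t=pt$, the map $\Phi_\sigma$ commutes with taking the constant term in $t$. For $5V(I_3)$ this term is $v=-2F_0^+e_0-\partial F_0^+e_1+e_3$. Proposition~\ref{prop:frobenius}(1) gives
\[
\Phi_\sigma v=p^3v+5p^3(\alpha_2e_1+\alpha_3e_0).
\]
Comparing coefficients of $e_0$, we find that $2(p^3F_0^+-\sigma F_0^+)$ equals $5p^3\alpha_3$ minus the $e_0$-coefficient of $\Phi_\sigma e_3$. That coefficient lies in $\Ical[1/p]$.
\end{proof}

\subsection{The global identity}

Put
\[
\psi_g=(-1)^{g-1}\bigl(F_g^+-p^{2g-3}\sigma F_g^+\bigr),\qquad
\Psi=s(\lambda)^2\sum_{g\geq0}\lambda^{2g-2}\psi_g .
\]

\begin{thm}[Global integrality]\label{thm:global}
We have $\Psi\in\Ical[[q-1]]$.
\end{thm}

\begin{proof}
\emph{Step 1: integrality at large radius.} The series $\Fcal^+-p^{-1}\sigma\Fcal^+$ is the part of \eqref{eq:GV} with $p\nmid j$. For such $j$, the ratio $s(j\lambda)^2/s(\lambda)^2$ is a unit of $\Z_p[[q-1]]$. Hence $\Psi\in\Z_p[[q-1,Q]]\subset\Ocal_z[[q-1]]$.

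\emph{Step 2: each $\psi_g$ lies in $\Ical[1/p]$.} For $g\geq2$ this follows from \eqref{eq:finite} and Lemmas~\ref{lem:ring} and~\ref{lem:lift}. For $g=0$ it is Lemma~\ref{lem:lift}. For $g=1$, note that $t-\sigma t/p=0$. By \eqref{eq:genus1}, $\psi_1$ is then a rational combination of the series $p^{-1}\log(f^p/\sigma f)$ for $f=I_0,J,\Delta,z$. Each of these lies in $\Ical$, because $f^p/\sigma f\in1+p\Ical$.

\emph{Step 3: comparison.} Each coefficient of $\Psi$ in powers of $q-1$ is a finite rational combination of the $\psi_g$. It therefore lies in $\Ical[1/p]\cap\Ocal_z=\Ical$.
\end{proof}

For later use we record that
\begin{equation}\label{eq:low}
\partial^3\psi_0=-(1-\sigma)C,\qquad \partial\psi_1=(1-\sigma)\,\partial F_1 .
\end{equation}

\begin{cor}[First denominators]\label{cor:staudt}
Put $m=(p-1)/2$. For $0\leq g<m$, both $\psi_g$ and $p\psi_{g+m}$ lie in $\Ical$, and
\[
p\,\psi_{g+m}\equiv(2-2g)\,\psi_g\pmod{p\Ical}.
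\]
\end{cor}

\begin{proof}
Define $y$ by $\lambda=\sum_{i\geq0}y^{p^i}/p^i$. The Artin--Hasse exponential shows that $\Z_p[[q-1]]=\Z_p[[y]]$, and $y$ is an odd function of $\lambda$. Hence $\Psi/s(\lambda)^2=\sum_{g\geq0}a_gy^{2g-2}$ with $a_g\in\Ical$. Now
\[
y^j=\lambda^j-\frac jp\,\lambda^{j+p-1}+O(\lambda^{j+2p-2}).
\]
For $g<m$ this gives $\psi_g=a_g$ and $\psi_{g+m}=a_{g+m}-(2g-2)a_g/p$.
\end{proof}

\section{Local periods and canonical coordinates}\label{sec:local}

This section expands $\Ical$ at an ordinary point and identifies the resulting polarization and Frobenius lift. We treat three cases together.
\begin{enumerate}
\item[(L)] The Landau--Ginzburg point, with $z=x^{-5}$ and $p\equiv1\pmod5$.
\item[(C)] The conifold point, with $x=\Delta$ and $h(5^{-5})\not\equiv0\pmod p$.
\item[(S)] An \emph{ordinary smooth fiber}: a point $z_0\in k\setminus\{0,5^{-5}\}$ at which $h(z_0)\neq0$ and the slopes are $0,1,2,3$. Here $x=z-\tilde z_0$ for a lift $\tilde z_0\in W$.
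\end{enumerate}
In each case, extend the expansion map $\Ocal_E\to\Ocal_x$ to a homomorphism $\iota\colon\Obar_E\to\Obar_x$. It preserves valuations and commutes with $D$. We write $\partial$ also for $(\iota J)^{-1}D$.

\subsection{The polarization}

\begin{prop}[Local periods]\label{prop:periods}
There are solutions $\omega_0,\omega_1\in K[[x]]$ of \eqref{eq:PF} and units $\Omega_0,\Omega_1\in W^\times$ such that, with $\tau=\omega_1/\omega_0$,
\[
\iota I_0=\Omega_0\,\omega_0,\qquad \iota J=\Omega_1\,D\tau .
\]
The vectors $V(\omega_0)$ and $V(\omega_1)$ are eigenvectors of $\Phi_{\sigma_x}$. In cases \textup{(L)} and \textup{(C)}, the pair $(\omega_0,\omega_1)$ is as in Section~\ref{sec:expansions}. In case \textup{(L)}, the series $\omega_0/x$ and $D\tau/x$ are units of $W[[x]]$. In the other two cases, $\omega_0$ and $D\tau$ are units of $W[[x]]$. In particular $\iota(\Ical)\subset\Ocal_x$.
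\end{prop}

\begin{proof}
\emph{Step 1: the unit period in cases \textup{(C)} and \textup{(S)}.} By Proposition~\ref{prop:frobenius}(5), $u=\iota(I_0/\sigma_zI_0)$ is a unit of $W[[x]]$. The lift $\sigma_z$ preserves this strictly henselian ring, so $y=u\,\sigma_z(y)$ has a solution in $W[[x]]^\times$. The element $\iota I_0$ is a $\Z_p^\times$-multiple of that solution. Hence $\iota I_0=\Omega_0\omega_0$ for a solution $\omega_0\in1+xW[[x]]$ of \eqref{eq:PF}. Since $\Phi_{\sigma_x}\iota e_0=\iota e_0$, the vector $V(\omega_0)$ is an eigenvector of slope $0$.

\emph{Step 2: holomorphic eigenvectors of slopes $0$ and $1$.} In case (S), an eigenvector of slope $1$ exists by hypothesis and the Dieudonn\'e--Manin theorem.

In case (C), let $N=d/d\log x$ act on the space of solutions. Then $N\Phi_{\sigma_x}=p\,\Phi_{\sigma_x}N$. So the vanishing period, which spans the image of $N$, is an eigenvector. If its slope is $r$, the slope on the quotient by $\ker N$ is $r+1$. The symplectic form pairs these two lines perfectly, so $2r+1=3$ and $r=1$.

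In case (L), the Frobenius matrix is a function of $z=x^{-5}$, and $p\equiv1\pmod5$. Hence each $V(\omega_j)$ is an eigenvector. By Proposition~\ref{prop:frobenius}(4), some $\omega_i$ has slope $0$ and some other $\omega_j$ has slope $1$.

In every case, denote the two eigen-solutions by $y_0$ and $y_1$.

\emph{Step 3: boundedness.} This step is Dwork's argument. Use the basis of Proposition~\ref{prop:frobenius}(3), and rescale $y_0$ so that its eigenvalue is $1$. Write $Y\in K[[x]]^4$ for the coordinates of $V(y_0)$, and $M$ for the Frobenius matrix. Then
\[
Y=M\,\sigma_x(M)\cdots\sigma_x^{n-1}(M)\,\sigma_x^n(Y),\qquad \sigma_x^n(Y)\equiv\varphi^n(Y(0))\pmod{x^{p^n}}.
\]
The matrix products are bounded uniformly in $n$, because Frobenius is triangular with diagonal $1,p,p^2,p^3$ in the basis $\iota e_j$. Thus $Y$ has entries in $W[[x]][1/p]$.

The same triangular form shows that an eigenvector of slope $0$ over $\Obar_x[1/p]$ is proportional to $\iota e_0$. Both vectors are horizontal, so the ratio lies in $K^\times$.

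Apply the same reasoning to $p^{-1}\Phi_{\sigma_x}$ on the second exterior power. We conclude that $y_0$ and $y_0Dy_1-y_1Dy_0$ lie in $W[[x]][1/p]$, and that they are constant multiples of $\iota I_0$ and $\iota(I_0^2J)$.

\emph{Step 4: absence of zeros.} By \eqref{eq:GV}, the series
\[
Q_2=\exp(\partial^2F_0/5)=Q\prod_{d\geq1}(1-Q^d)^{-d^2n_{0,d}/5}
\]
is a coordinate on $\Z_p[[z]]$, and $\partial_2:=5C^{-1}\partial$ equals $Q_2\,d/dQ_2$. Therefore $\partial^p=\partial$ and $\partial_2^p=\partial_2$ on $\Ical/p$. A derivation of $k((x))$ is determined by its value on $z$, so the same identities hold on $k((x))$.

Suppose a derivation $f\,d/dx$ of $k((x))$ has $f$ of order $l\geq2$. Its $p$-th power sends $x$ to a series of order at least $1+p(l-1)>l$, so it is not equal to its own $p$-th power. Hence the coefficients of both $\partial$ and $\partial_2$ have order at most $1$ modulo $p$.

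In cases (C) and (S), let $b\geq0$ be the order of $\iota J$ modulo $p$. By \eqref{eq:genus0}, the coefficient of $\partial_2$ has order $2b+1$ in case (C) and $2b$ in case (S). Thus $b=0$.

In case (L), let $a,b\geq0$ be the orders modulo $p$ of $\iota I_0/x$ and $\iota(I_0^2J)/x^3$. The coefficients of $\partial$ and $\partial_2$ have orders $2a-b$ and $2b-2a$. So $(a,b)$ is $(0,0)$ or $(1,1)$. On the other hand $a\equiv i$ and $b\equiv i+j-1\pmod5$, with $i\neq j$. This excludes $(1,1)$ and forces $(i,j)=(0,1)$.

An element of $W[[x]]$ with order zero modulo $p$ is a unit. This gives the assertions about units, and comparison of leading coefficients gives $\Omega_0,\Omega_1\in W^\times$. In case (S) we take $\omega_1$ to be a multiple of $y_1$ for which $D\tau$ is a unit.
\end{proof}

\subsection{The canonical coordinate}

From now on, $t$ denotes the local flat coordinate $\Omega_1\tau$. Thus $\partial=d/dt$. Put $Q=e^t$ and $T=Q-1$.

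\begin{prop}[Local form of the lift]\label{prop:coordinate}
We have $W[[T]]=W[[x]]$. In cases \textup{(L)} and \textup{(C)}, $T$ is a unit multiple of $x$. If $\sigma'$ is the lift of Frobenius on $\Ocal_x$ with $Q\mapsto Q^p$, then $\iota\sigma=\sigma'\iota$ on $\Ical$.
\end{prop}

\begin{proof}
Let $\delta\in p\Ocal_x$ be the displacement \eqref{eq:taylor} between $a=\iota\sigma$ and $b=\sigma_x\iota$. By Lemma~\ref{lem:lift} and $\nabla_\partial e_1=-e_0$,
\[
\Phi_{\sigma_x}\iota e_1=p\,\iota e_1-\delta\,\iota e_0 .
\]
The entries of $e_1$ are differential polynomials in $I_0$ and $J$. Proposition~\ref{prop:periods} therefore gives $\iota e_1=V(\Omega_0\Omega_1\omega_1)-t\,\iota e_0$. The first vector on the right is an eigenvector, say with eigenvalue $\beta$. Hence
\[
\Phi_{\sigma_x}\iota e_1=\beta\,\iota e_1-(\sigma_xt-\beta t)\,\iota e_0 .
\]
The three vectors here have entries in $W[[x]][1/px]$, so we may compare the two formulas. We get $\beta=p$ and $\sigma_xt-pt=\delta\in pW[[x]]$.

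The constant term of this relation shows that $t(0)\in pW$. In cases (L) and (C) we have $t(0)=0$. The Dieudonn\'e--Dwork lemma gives $Q\in W[[x]]$. Since $dt/dx$ is a unit, $T$ is a coordinate.

Finally, $\delta=\log(\sigma_x(Q)/Q^p)$ is also the displacement between $\sigma'\iota$ and $\sigma_x\iota$. The second identity in \eqref{eq:taylor} then gives $\iota\sigma=\sigma'\iota$.
\end{proof}

We now write $\sigma$ for $\sigma'$. On $W[[T]][1/p]\subset K[[t]]$ it is the operator of the introduction. We call the elements of $W[[T]][1/p]$ \emph{holomorphic}.

\section{Assembly and calibration}\label{sec:assembly}

This section expands Theorem~\ref{thm:global} at the three kinds of points and derives the congruences.

\subsection{Assembly}

The following lemma handles the unstable terms. For $g=0$ and $g=1$ we prescribe only a derivative of the potential.

\begin{lem}[Local assembly]\label{lem:assembly}
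Let $\chi_g\in\Ocal_x[1/p]$ satisfy $s(\lambda)^2\sum_g\lambda^{2g-2}\chi_g\in\Ocal_x[[q-1]]$. Suppose that there are holomorphic $H_0$, $H_1$, and $G_g$ for $g\geq2$, with
\[
\partial^3\chi_0=(1-\sigma)H_0,\qquad \partial\chi_1=(1-\sigma)H_1,\qquad \chi_g=(1-p^{2g-3}\sigma)G_g .
\]
Then there are $G_0,G_1\in K[[t]]$ with $\partial^3G_0=H_0$ and $\partial G_1=H_1$ such that $\sum_g\lambda^{2g-2}G_g$ is GV-integral.
\end{lem}

\begin{proof}
The operator $\partial=(1+T)\,d/dT$ preserves the space of polar parts $\sum_{j\geq1}a_jT^{-j}$. It is injective on that space, by induction on $j$. Hence $\chi_0$ and $\chi_1$ are holomorphic, and so is every $\chi_g$. The coefficients of $s(\lambda)^2\sum\lambda^{2g-2}\chi_g$ in powers of $q-1$ are then holomorphic and lie in $\Ocal_x$. So this series belongs to $\Lambda$.

Choose any primitives $G_0$ and $G_1$. The differences $\chi_0-(1-p^{-3}\sigma)G_0$ and $\chi_1-(1-p^{-1}\sigma)G_1$ are a quadratic polynomial in $t$ and a constant. The maps $1-p^{-j}\varphi$ are bijective on $K$ for $j=1,2,3$. We can therefore change the unstable terms so that both differences vanish. Then the left side of \eqref{eq:def} is the series above.
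\end{proof}

\begin{thm}[Landau--Ginzburg and smooth points]\label{thm:regular}
In case \textup{(L)}, the series \eqref{eq:intro-LG} is GV-integral for a suitable choice of unstable terms. In case \textup{(S)}, the same holds for $\sum_g(-1)^{g-1}\lambda^{2g-2}(\iota F_g-c_g)$, where the terms of genus zero and one are primitives of $\iota C$ and $\iota\partial F_1$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:periods}, the functions $\iota C$, $\iota\partial F_1$, and $\iota F_g$ for $g\geq2$ lie in $W[[x]][1/px]$. In case (S) they have no pole. In case (L), formula \eqref{eq:finite} gives $\iota F_g=\Omega_0^{2g-2}F_g^{\LG}(t/\Omega_1)$, and the same holds for the derivatives in genus zero and one. These series have no pole, by Theorem~\ref{thm:quoted}(1) and Section~\ref{sec:expansions}.

Apply Lemma~\ref{lem:assembly} to
\[
\chi_g=\iota\psi_g,\qquad H_0=-\iota C,\qquad H_1=\iota\partial F_1,\qquad G_g=(-1)^{g-1}(\iota F_g-c_g).
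\]
Its hypotheses are supplied by Theorem~\ref{thm:global}, formula \eqref{eq:low}, and Proposition~\ref{prop:coordinate}.
\end{proof}

\subsection{Calibration at the conifold}

In case (C), put $\kappa=\sqrt5/(\Omega_0\Omega_1)\in W^\times$. Since $D\tau=-1$ at $\Delta=0$, formulas \eqref{eq:genus0} and \eqref{eq:genus1} and Theorem~\ref{thm:quoted}(2) give
\begin{equation}\label{eq:poles}
\begin{gathered}
\iota C=-\frac{\kappa^2}t+O(1),\qquad \iota\partial F_1=-\frac1{12t}+O(1),\\
(-1)^{g-1}\iota F_g=\frac{B_{2g}}{2g(2g-2)}(\kappa t)^{2-2g}+O(1).
\end{gathered}
\end{equation}
All these functions lie in $W[[T]][1/pT]$. To match them with $\Fcal^{\con}$, we must know that $\kappa t$ is again a canonical coordinate.

\begin{lem}[Calibration]\label{lem:kappa}
The constant $\kappa$ lies in $\Z_p^\times$.
\end{lem}

\begin{proof}
\emph{Step 1: the square.} By \eqref{eq:low}, the form $(1-\sigma)(\iota C)\,dt$ is exact over $\Ocal_x[1/p]$, so its residue vanishes. The residue of $\sigma(f)\,dt$ is $\varphi$ of the residue of $f\,dt$. Thus $\varphi(\kappa^2)=\kappa^2$. It follows that $\kappa^2\in\Z_p^\times$ and $\kappa^{p-1}\equiv\pm1\pmod p$.

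\emph{Step 2: the sign.} Put $m=(p-1)/2\geq3$. Corollary~\ref{cor:staudt} with $g=0$ gives
\[
(-1)^{m-1}pF_m^+\equiv p\psi_m\equiv2\psi_0\pmod p .
\]
Applying $\partial^3$ and \eqref{eq:low}, we obtain
\[
(-1)^{m-1}\partial^3(pF_m)\equiv2(C^p-C)\pmod p .
\]
We compare the coefficients of $T^{-p}$ after applying $\iota$. On the right the coefficient is $-2\kappa^{2p}$. On the left, \eqref{eq:poles} and $pB_{p-1}\equiv-1$ give
\[
\frac{pB_{p-1}}{(p-1)(p-3)}\,(3-p)(2-p)(1-p)\,\kappa^{3-p}\equiv-2\kappa^{3-p}.
\]
Hence $\kappa^{3(p-1)}\equiv1$, and so $\kappa^{p-1}\equiv1\pmod p$. Together with $\kappa^2\in\Z_p^\times$, this proves the lemma.
\end{proof}

\begin{thm}[The all-genus gap]\label{thm:conifold}
In case \textup{(C)}, formula \eqref{eq:intro-con} holds with $\Omega=\Omega_0$ and with $\Gcal$ GV-integral, for a suitable choice of unstable terms.
\end{thm}

\begin{proof}
\emph{Step 1: rescaling.} By Lemma~\ref{lem:kappa}, replacing $t$ by $\kappa t$ changes neither $W[[T]]$ nor $\sigma$. After this replacement $\tau=\Omega_0t/\sqrt5$. The left side of \eqref{eq:intro-con} has the polar terms \eqref{eq:poles} with $\kappa=1$. The relations \eqref{eq:low} keep their form when $C$ and $\partial F_1$ are read as derivatives in the new coordinate.

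\emph{Step 2: the resolved conifold.} The coefficient of $\lambda^{2g-2}$ in $\Fcal^{\con}$ is
\[
\frac{(2g-1)B_{2g}}{(2g)!}\,\Li_{3-2g}(Q).
\]
For $g\geq2$, the function $\Li_{3-2g}(e^t)$ is rational in $Q$ and equals $(2g-3)!\,t^{2-2g}+O(1)$. The third derivative of the genus-zero term is $-Q/(1-Q)$. The first derivative of the genus-one term is $Q/(12(1-Q))$. Thus $\Fcal^{\con}$ has the same polar terms as the left side of \eqref{eq:intro-con}. The differences, taken after the same derivatives in genus zero and one, are holomorphic.

\emph{Step 3: its Frobenius defect.} We have
\[
\Psi^{\con}:=s(\lambda)^2\Bigl(\Fcal^{\con}-\frac1p\sigma\Fcal^{\con}\Bigr)
=-\sum_{p\nmid j}\frac{s(\lambda)^2}{j\,s(j\lambda)^2}\,Q^j .
\]
Each coefficient of $s(\lambda)^2/(j\,s(j\lambda)^2)$ in powers of $q-1$ is a continuous $\Z_p$-valued function of $j\in\Z_p^\times$. Modulo any power of $p$ it is periodic, with period a power of $p$. So each coefficient of $\Psi^{\con}$ lies in the $p$-adic completion of $\Z_p[Q,1/(1-Q)]$. This ring maps to $\Ocal_x$ compatibly with $\partial$ and $\sigma$.

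\emph{Step 4: conclusion.} By Theorem~\ref{thm:global}, $\iota\Psi-\Psi^{\con}\in\Ocal_x[[q-1]]$. Apply Lemma~\ref{lem:assembly} to this series and to the holomorphic differences of Step~2.
\end{proof}

Theorems~\ref{thm:regular} and~\ref{thm:conifold} together prove Theorem~\ref{thm:intro}.

\subsection{Congruences and the product formula}

In case (L), for $g\geq0$ and $n\geq3$, put
\[
M_{g,n}=(-1)^{g-1}\,\Theta_{g,n}\cdot(1-p^{2g-3+n}\varphi)\bigl(\Omega_0^{2g-2}\Omega_1^{-n}\bigr),\qquad
b_{g,n}=\sum_{i=0}^g\frac{2\,(2g)!}{(2g-2i+2)!}\,M_{i,n}.
\]

\begin{cor}[Congruences for FJRW invariants]\label{cor:FJRW}
Let $p\equiv1\pmod5$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item There is a $W$-valued measure $\mu$ on $\Z_p^2$ such that $b_{g,n}=\int u^{2g}v^n\,d\mu(u,v)$. In particular $b_{g,n}\equiv b_{g',n'}\pmod{p^r}$ whenever $(2g,n)\equiv(2g',n')$ modulo $(p-1)p^{r-1}$ and $2g,2g',n,n'\geq r$.
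\item If $2g<p-1$, $n\geq1$, and $2g+n\geq4$, then $\Theta_{g,n}$ and $p\,\Theta_{g+(p-1)/2,n}$ are $p$-integral and satisfy \eqref{eq:intro-staudt}.
\end{enumerate}
\end{cor}

\begin{proof}
An element of $\Lambda$ has the form $\int e^{u\lambda+vt}\,d\mu$ for a unique measure $\mu$. Apply this to $\iota\Psi$. We have $\partial^n\iota\psi_g|_{t=0}=M_{g,n}$ and $s(\lambda)^2=\sum_{j\geq1}2\lambda^{2j}/(2j)!$. So $b_{g,n}$ is the stated moment, and the congruences follow from Euler's theorem.

For (2), apply $\partial^n$ to Corollary~\ref{cor:staudt} and set $t=0$. The formula for $M_{g,n}$ remains valid in this range. Since $2g-3+n\geq1$, the operator $1-p^{2g-3+n}\varphi$ multiplies each unit by a factor congruent to $1$. With $m=(p-1)/2$, we obtain the integrality assertions and
\[
(-1)^m\,\Omega_0^{p-1}\,p\,\Theta_{g+m,n}\equiv(2-2g)\,\Theta_{g,n}\pmod p .
\]
By Proposition~\ref{prop:frobenius}(5), $I_0^{1-p}\equiv h$. Comparing leading coefficients at $x=0$ gives
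\[
\Omega_0^{1-p}\equiv\frac{(p-1)!}{\bigl(\frac{p-1}5\bigr)!^{\,5}}\equiv-\frac{1}{\bigl(\frac{p-1}5\bigr)!^{\,5}}\pmod p .\qedhere
\]
\end{proof}

\begin{rem}
Take $p=11$, $g=0$, and $n=8$. Formula \eqref{eq:genus0} gives $\Theta_{0,8}=8/3125$. The genus-five orbifold expansion of \cite{HKQ09}, rescaled to our normalization, gives
\[
\Theta_{5,8}=\frac{8!\cdot108607458385}{28740096\cdot5^{16}} .
\]
Both sides of \eqref{eq:intro-staudt} are congruent to $6$ modulo $11$. This check is not used in the proofs.
\end{rem}

\begin{cor}[Product formula]\label{cor:product}
Let $\Gcal$ be GV-integral, and put $R=\Gcal(t+\lambda)+\Gcal(t-\lambda)-2\Gcal(t)$. Then $\exp(R-R(0,0))\in\Lambda^\times$. In case \textup{(C)}, formula \eqref{eq:intro-product} holds.
\end{cor}

\begin{proof}
The shift $S\colon Q\mapsto qQ$ commutes with $\sigma$, and $(S-1)\Lambda\subset(q-1)\Lambda$. Hence $S+S^{-1}-2=S^{-1}(S-1)^2$ maps $\Lambda$ into $s(\lambda)^2\Lambda$. Applying this operator to \eqref{eq:def} gives $R-p^{-1}\sigma R\in\Lambda$. The Dieudonn\'e--Dwork lemma proves the first assertion. For the second, note that
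\[
(S+S^{-1}-2)\Fcal^{\con}=-\sum_{j\geq1}\frac{Q^j}j=\log(1-Q),
\]
and apply the first assertion to the remainder in Theorem~\ref{thm:conifold}.
\end{proof}

\end{document}
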